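\documentclass[12pt]{extarticle}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

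\title{\bf Canonical Forms of Loop Amplituhedra\\ and the BDS Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We integrate the canonical forms of loop amplituhedra, using a mass regulator. For every number of particles, helicity and loop order, we prove that the divergences exponentiate with universal coefficients, and that the finite part satisfies the anomalous dual conformal Ward identity. For four and five particles this gives the Bern--Dixon--Smirnov formula at all loop orders. We also show that ratio functions are absolutely convergent parametric integrals.
\end{abstract}

\section{Introduction}

The amplituhedron of Arkani-Hamed and Trnka \cite{AT} is a semi-algebraic set whose canonical form is the integrand of a scattering amplitude in planar $\mathcal N=4$ super Yang--Mills theory. Mathematical work has concentrated on the set and its form. Ranestad, Sinn and Telen \cite{RST} showed that the simplest one-loop amplituhedron is a positive geometry, by finding where the numerator of its form must vanish. Koefler, Pavlov and Sinn \cite{KPS} extended this to all tree amplituhedra with $m=2$, and Galashin \cite{Gal} triangulated all loop amplituhedra. To obtain an amplitude, one still has to integrate the form. We study this integral at an arbitrary loop order. No physics is needed for the statements or the proofs.

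Let $0\le k\le n-4$, and let $Z\in\R^{n\times(k+4)}$ have positive maximal minors and rows $Z_i$. The $k$-planes $Y\subset\R^{k+4}$ complementary to the span of $Z_1,\dots,Z_4$ form an affine space $\R^{4k}$. Projection along $Y$ sends $Z_i$ to a vector $z_i\in\R^4$, where $z_1,\dots,z_4$ is the standard basis. Put $z_{i+n}=(-1)^{k-1}z_i$ and $X_i=z_i\wedge z_{i+1}$. Brackets denote $4\times4$ determinants. Indices $i,j$ are \emph{non-adjacent} if $i-j\not\equiv0,\pm1$ modulo $n$.

\begin{definition}[Loop amplituhedron \cite{ATT}]\label{def:A}
The set $\cA_{n,k,L}=\cA_{n,k,L}(Z)$ consists of all $(Y,\ell_1,\dots,\ell_L)\in\R^{4k}\times\Gr(2,4)^L$ such that, for suitable bivectors representing the lines $\ell_a$,
\begin{enumerate}
\item $\langle X_iX_j\rangle>0$ for non-adjacent $i,j$, and $(\langle z_1z_2z_3z_j\rangle)_{4\le j\le n}$ has $k$ sign flips,
\item $\langle \ell_aX_i\rangle>0$ for all $a,i$, and each sequence $(\langle\ell_az_1z_j\rangle)_{2\le j\le n}$ has $k+2$ sign flips,
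\item $\langle\ell_a\ell_b\rangle>0$ for $a\ne b$.
\end{enumerate}
\end{definition}

\begin{remark}
The closure of $\cA_{n,0,1}$ is the amplituhedron in $\Gr(2,4)$ studied in \cite{RST}. The case $L=0$ is the sign flip description of the tree amplituhedron with $m=4$.
\end{remark}

The set $\cA_{n,k,L}$ has a canonical form $\Omega_L$, see Section \ref{sec:2}. Fix a point $Y\in\cA_{n,k,0}$ at which $\Omega_0$ does not vanish. For $k=0$ this is no condition. The quotient $\omega_L=\Omega_L/\Omega_0$ at $Y$ is a rational top form on $\Gr(2,4)^L$.

A \emph{frame} is a decomposable bivector $I$ with $\langle IX_i\rangle>0$ for all $i$. Choose a basis $e_1,\dots,e_4$ of determinant one with $I=e_3\wedge e_4$. The lines disjoint from $I$ are the row spans of matrices $({\rm id}_2\mid y)$ with $y\in\R^{2\times2}$. We write $y^2$ for the quadratic form $\det y$. The lines $X_i$ become points $x_i$. The number $x_{ij}^2=(x_i-x_j)^2$ is positive for non-adjacent $i,j$ and zero otherwise. In this chart
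\begin{equation}\label{eq:integrand}
\omega_L=\frac{N(y_1,\dots,y_L)}{\prod_{e\in E}D_e}\,dy,\qquad D_{ai}=(y_a-x_i)^2,\quad D_{ab}=(y_a-y_b)^2,
\end{equation}
where $N$ is a polynomial and $E$ indexes all pairs $\{a,x_i\}$ and $\{a,b\}$. The Feynman integral of \eqref{eq:integrand} diverges. We regulate it by replacing $D_{ai}$ with $D_{ai}+\eps$ in the denominator, where $\eps$ is a squared mass. As usual, the integral is defined through Schwinger parameters:
\begin{equation}\label{eq:I}
\cI_\eps(\omega_L)=\int_{\R_{>0}^E}\cG[N]\,e^{-\eps\sigma}\,d\alpha,\qquad
\cG[N]=\frac1{\pi^{2L}}\int_{\mathbb H^L}N\,e^{-\sum_e\alpha_eD_e},\qquad \sigma=\sum_{a,i}\alpha_{ai}.
\end{equation}
Here $\mathbb H\subset\C^{2\times2}$ is the Euclidean space of quaternions, on which $y^2$ is positive definite. The \emph{amplitude} is the formal power series
\[ M=1+\sum_{L\ge1}\frac{(-g^2)^L}{L!}\,\cI_\eps(\omega_L). \]
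Put $\lambda_{ij}=\log(x_{ij}^2/\eps)$ and $\lambda_i=\lambda_{i-1,i+1}$. Define $Q_4=\lambda_1\lambda_2$ and, for $n\ge5$,
\begin{equation}\label{eq:Q}
Q_n=\sum_{i=1}^n\psi_i(\lambda_i-\psi_{i+1}),\qquad
\psi_i=\tfrac12(\lambda_{i-1}+\lambda_i+\lambda_{i+1}-\lambda_{i-2,i+1}-\lambda_{i-1,i+2}).
\end{equation}

\begin{theorem}\label{thm:main}
There are power series $\Gamma(g)=4g^2+\cdots$ and $B(g)$ with the following property. For all $n,k,Z,Y$ as above and every frame $I$, the integrals $\cI_\eps(\omega_L)$ converge absolutely for $\eps>0$, and
\begin{equation}\label{eq:main}
\log M=-\tfrac12\,\Gamma(g)\,Q_n+B(g)\sum_{i=1}^n\lambda_i+R(g)+o(1)\qquad(\eps\to0).
\end{equation}
The series $R(g)$ is independent of $\eps$ and locally constant in $I$. Each coefficient of the error term is $O(\eps^\delta)$ for some $\delta>0$.
\end{theorem}

Thus $\log M$ diverges at most like $\log^2\eps$ at every loop order. The series $\Gamma$ is called the cusp anomalous dimension. The statement about $I$ is the anomalous dual conformal Ward identity. For small $n$ it determines the amplitude up to constants.

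\begin{corollary}[BDS formula]\label{cor:BDS}
Let $k=0$, $n\in\{4,5\}$ and $I\in\cA_{n,0,1}(Z)$. There are series $R_4(g),R_5(g)$, independent of $Z$ and $I$, such that up to $o(1)$
\begin{align*}
\log M&=-\tfrac12\Gamma\,\lambda_1\lambda_2+2B\,(\lambda_1+\lambda_2)+R_4 && (n=4),\\
\log M&=-\tfrac18\Gamma\sum_i\lambda_i(\lambda_i+2\lambda_{i+1}-2\lambda_{i+2})+B\sum_i\lambda_i+R_5 && (n=5).
\end{align*}
\end{corollary}

Two related quantities need no regulator. For a finite set $A$ of loops, write $\omega_A$ for $\omega_{|A|}$ in the variables indexed by $A$. The forms for $k=0$ depend rationally on $z_1,\dots,z_n$. Let $\omega_A^{\rm MHV}$ be their values at the configuration given by $(Z,Y)$. The \emph{connected} forms $\omega^c_A$ and the \emph{ratio} forms $\omega_A^{\rm rat}$ are defined recursively by
\begin{equation}\label{eq:conn}
\omega_A=\sum_{\{A_1,\dots,A_r\}}\omega^c_{A_1}\wedge\dots\wedge\omega^c_{A_r}=\sum_{S\subset A}\omega_S^{\rm rat}\wedge\omega^{\rm MHV}_{A\setminus S},
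\end{equation}
where the first sum runs over the set partitions of $A$.

\begin{theorem}\label{thm:finite}
Let $L\ge1$ and fix a frame.
\begin{enumerate}
\item For generic $(Z,Y)$, the integral $\cI_0(\omega^{\rm rat}_{[L]})$ converges absolutely.
\item Fix $y_0$ with $(y_0-x_i)^2>0$ for all $i$. Then the Schwinger integral of $\omega^c_{\{0\}\cup[L]}$ over $y_1,\dots,y_L$, in which $y_0$ is one more external point, converges absolutely at $\eps=0$.
\end{enumerate}
\end{theorem}

These two integrals are known as the ratio function and as the Wilson loop with a Lagrangian insertion.

The BDS formula was conjectured in dimensional regularization in \cite{ABDK,BDS}. Its version with a mass regulator was formulated and checked at low loop orders in \cite{AHPS,HNSS}. Drummond, Henn, Korchemsky and Sokatchev derived the Ward identity for Wilson loops, observed that it implies the formula for $n=4,5$, and conjectured it for all amplitudes \cite{DHKS1,DHKS2}. These statements are accepted in physics, on the basis of infrared factorization in gauge theory combined with the Wilson loop duality or with a symmetry of the massive theory \cite{AHPS,CO}. To our knowledge there was no mathematical proof at all loop orders, and no derivation from Definition \ref{def:A}. Finiteness of ratio functions without a regulator was expected at all orders in \cite{BT}, and was established at two loops, in momentum space, in \cite{BLP}. Our theorems concern the integrals \eqref{eq:I}, where the regulator multiplies the four-dimensional integrand as in \cite{BCT}. We do not treat dimensional regularization, and we do not compute the higher coefficients of $\Gamma$.

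As in \cite{RST}, we read off zeros of the numerator from the real geometry. The idea that the inequalities for the logarithm exclude most divergent regions is due to Arkani-Hamed, Henn and Trnka \cite{AHT}. Soft and collinear conditions on integrands are also used in \cite{CH}. We then show that these zeros suffice for convergence, by describing the normal fan of a Newton polytope. For the role of such polytopes see \cite{AHM,CKN}. Their facets have been classified for related expansions of massless integrals in \cite{GHJMS,Ma}. We give a direct proof of the description that we need. The only substantial input about amplituhedra is Galashin's triangulation.

Section \ref{sec:2} defines canonical forms and shows that they commute with limits. Section \ref{sec:3} applies this to two degenerations of $\cA_{n,k,L}$. Section \ref{sec:4} is combinatorial and treats the Newton polytope. In Section \ref{sec:5} we bound the integrand of \eqref{eq:I} and prove Theorem \ref{thm:finite}. Section \ref{sec:6} proves Theorem \ref{thm:main} and Corollary \ref{cor:BDS}.

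\section{Loop amplituhedra and canonical forms}\label{sec:2}

Already at two loops, the amplituhedron is not a positive geometry in the recursive sense \cite{DHS}. We use a variant of the cohomological definition of Brown and Dupont \cite{BD}.

Let $\chi:\R^d\to\mathbb Z$ be a semi-algebraic function, considered up to sets of measure zero. Suppose that $\chi$ is locally constant on the real points of $V=\{f\ne0\}\subset\C^d$, where $f\neq 0$ is a real polynomial. With the standard orientation of $\R^d$, it defines a Borel--Moore cycle in $V$. So it has an intersection number $\zeta\cdot\chi$ with every compact $d$-cycle $\zeta$ in $V$. A \emph{dlog form} is an integer combination of forms $\dlog f_1\wedge\dots\wedge\dlog f_d$ with rational functions $f_j$.

\begin{definition}\label{def:can}
A dlog form $\Omega$ is a \emph{canonical form} of $\chi$ if, for some such $V$ on which $\Omega$ is regular, $\int_\zeta\Omega=(2\pi\sqrt{-1})^d\,\zeta\cdot\chi$ for all compact $d$-cycles $\zeta$ in $V$.
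\end{definition}

The condition persists when $V$ shrinks. We identify sets with their indicator functions.

\begin{example}
The homology of $(\C^*)^d$ in degree $d$ is generated by a torus which meets $\R^d_{>0}$ once. We fix the sign of intersection numbers so that $\R^d_{>0}$ has the canonical form $\Omega_+=\dlog y_1\wedge\dots\wedge\dlog y_d$.
\end{example}

\begin{lemma}\label{lem:can}
Canonical forms have the following properties.
\begin{enumerate}
\item They are unique, additive in $\chi$, multiplicative on products, and compatible with real birational maps that preserve the orientation.
\item If a real rational map $\varphi:\R^d\dashrightarrow\R^d$ is regular and injective on $\R^d_{>0}$, then $\varphi(\R^d_{>0})$ has the canonical form $\pm\varphi_*\Omega_+$.
\item All poles are simple. If $\chi$ is locally constant where $f\ne0$, then they lie in $\{f=0\}$.
\item If $\chi$ is invariant under a nontrivial one-parameter group of unipotent linear maps and has a canonical form, then that form is zero.
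\end{enumerate}
\end{lemma}

\begin{proof}
A logarithmic form on a smooth variety is zero if all its periods vanish \cite[\S3.2]{Del}. This gives uniqueness. The rest of part 1 follows from the definition and the K\"unneth formula.

For part 2, shrink $V$ so that $\varphi$ restricts to a finite covering of $V$ by an open subset of $(\C^*)^d$. Then $\int_\zeta\varphi_*\Omega_+=\int_{\varphi^{-1}\zeta}\Omega_+$ and $\varphi^{-1}\zeta\cdot\R^d_{>0}=\pm\,\zeta\cdot\varphi(\R^d_{>0})$. The sign is constant, since $\varphi$ is injective on a connected set. The trace $\varphi_*\Omega_+$ is the image under $\dlog$ of the norm of $\{y_1,\dots,y_d\}$ in Milnor $K$-theory \cite[\S7.3]{GS}, so it is a dlog form.

A dlog form has simple poles, and its residues are dlog forms. Let $H$ be a polar divisor not contained in $\{f=0\}$. The tube around a cycle in a small Zariski open subset of $H$ bounds in $\{f\ne0\}$, so its intersection number with $\chi$ is zero. Hence the residue along $H$ has no periods and vanishes. This contradiction proves part 3.

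In part 4, the form is invariant by uniqueness. In suitable birational coordinates the group translates a single coordinate. A nonzero invariant form has a double pole where this coordinate is infinite, so it is not a dlog form.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $\phi_\tau$ multiply each coordinate of $\R^d$ by an integer power of $\tau$. If $\chi$ has the canonical form $\Omega$, then $\lim_{\tau\to0}\phi_\tau^*\Omega$ exists and is the canonical form of $\lim_{\tau\to0^+}\chi\circ\phi_\tau$.
\end{lemma}

\begin{proof}
For a polynomial $p\ne0$, write $p\circ\phi_\tau=\tau^rp_\tau$, where $p_\tau$ is polynomial in $\tau$ and $p_0\ne0$. Then $\phi_\tau^*\dlog p$ tends to $\dlog p_0$. So the limit of $\phi_\tau^*\Omega$ exists and is a dlog form. We may assume that all polynomials $p$ used to write $\Omega$ divide the polynomial $f$ defining $V$. Let $\zeta$ be a compact cycle in $\{f_0\ne0\}$. For small $\tau>0$, the polynomial $f_\tau$ has no zeros on a fixed compact neighborhood of $\zeta$. There $\chi\circ\phi_\tau$ is independent of $\tau$, and $\phi_\tau^*\Omega$ converges uniformly. Now apply Definition \ref{def:can} to $\phi_\tau(\zeta)$ and let $\tau\to0$.
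\end{proof}

Every basis of $\R^4$ gives a chart $\R^{2\times2}$ of $\Gr(2,4)$. The bracket of two lines in this chart is $(y-y')^2$ times the determinant of the basis. The transition maps have Jacobians which are squares, so all these charts define the same orientation. Hence Definition \ref{def:can} applies to $\R^{4k}\times\Gr(2,4)^L$. We use the BCFW triangulation in the following form.

\begin{theorem}[Galashin \cite{Gal}]\label{thm:gal}
The BCFW cells triangulate $\cA_{n,k,L}(Z)$. That is, there are finitely many injective maps from $\R_{>0}^{4k+4L}$, rational in the cell coordinates and in $Z$, whose images partition $\cA_{n,k,L}(Z)$ up to a set of measure zero.
\end{theorem}

By Lemma \ref{lem:can}, the canonical form $\Omega_L$ of $\cA_{n,k,L}$ exists. It is the sum of the forms of the BCFW cells, and it is symmetric in the loops. To locate its poles, we interpret sign flips as angles, following \cite{ATT} and \cite[Section 3]{RST}.

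\begin{lemma}\label{lem:flips}
Where the inequalities of Definition \ref{def:A} hold, the numbers of sign flips are locally constant, and they do not change when the labels of the $z_i$ are shifted cyclically.
\end{lemma}

\begin{proof}
The images of the $z_j$ in the plane $\R^4/\ell_a$ turn in one direction, in steps smaller than $\pi$. The total angle from $z_i$ to $z_{i+n}=\pm z_i$ is $r\pi$, for an integer $r$ which is locally constant and independent of $i$. The sequence $(\langle\ell_az_iz_j\rangle)_{i<j<i+n}$ has $r-1$ sign flips.

In the same way, the images of $z_{i+3},\dots,z_{i+n}$ in $\R^4/X_{i+1}$ turn through a total angle $\theta$. It is not a multiple of $\pi$, since $\langle X_iX_{i+2}\rangle\ne0$. Measure angles from the last and from the first vector. This shows that $(\langle z_iz_{i+1}z_{i+2}z_j\rangle)_{i+2<j<i+n}$ and its shift by one both have $\lfloor\theta/\pi\rfloor$ sign flips.
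\end{proof}

Therefore $\Omega_L$ has at most simple poles, and only along the divisors defined by the brackets $\langle X_iX_j\rangle$ for non-adjacent $i,j$, $\langle\ell_aX_i\rangle$ and $\langle\ell_a\ell_b\rangle$. This proves \eqref{eq:integrand}. It also shows that the numerator, as a polynomial in the loops, has coefficients which are regular at the chosen point $Y$. So identities for the numerator may be checked for generic $Y$.

\section{Zeros of the numerator}\label{sec:3}

An \emph{integrand} on a set $A$ of loops is a rational top form on $\Gr(2,4)^A$ with at most simple poles along $\langle\ell_aX_i\rangle=0$ and $\langle\ell_a\ell_b\rangle=0$, and no other poles. We consider two degenerations of a subset $S\subset A$. In the first, the lines in $S$ collide. Let $\ord_S\omega$ be the order of vanishing of the rational function $\omega/dy$ along the diagonal $\{y_a=y_b:a,b\in S\}$. It is independent of the chart.

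\begin{definition}
An integrand $\omega$ is \emph{tame} if $\ord_S\omega\ge5-4|S|$ whenever $|S|\ge2$. Equivalently, its numerator vanishes to order at least $(|S|-1)(|S|-4)+1$ along each diagonal.
\end{definition}

Sums of tame integrands are tame. So are products in disjoint sets of loops: if $S$ meets both sets, then the order of the product is at least $8-4|S|$.

\begin{proposition}\label{prop:tame}
The integrands $\omega_A$ are tame.
\end{proposition}

\begin{proof}
Fix $b\in S$. Take the differences $y_a-y_b$ for $a\in S\setminus\{b\}$ as coordinates, scale them by $\tau$, and apply Lemma \ref{lem:limit} to the amplituhedron. In the limit, each condition involving only one loop of $S$ becomes a condition on $y_b$. The differences enter only through the signs of $(y_a-y_{a'})^2$ for $a,a'\in S$. So the limit set is invariant under left multiplication of all differences by a common unipotent $2\times2$ matrix. By Lemma \ref{lem:can}, the limit form is zero. The scaling has Jacobian $\tau^{4|S|-4}$, which gives $\ord_S\omega_A>4-4|S|$.
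\end{proof}

In the second degeneration, the lines in $S$ approach the pencil spanned by $X_i$ and $X_{i+1}$. Call a basis of $\R^4$ \emph{adapted to $i$} if, in its chart, $X_i$ is the point $0$ and $X_{i+1}$ is the point $J={\rm diag}(1,0)$. In such a chart we put
\[ y=\begin{pmatrix}t&v\\-v'&u\end{pmatrix},\qquad \kappa_\tau(t,v,v',u)=(t,\tau v,\tau v',\tau^2u). \]
The map $\kappa_\tau$ fixes the line through $0$ and $J$ pointwise, and it multiplies $(y-y')^2$ by $\tau^2$. The \emph{collinear limit} of $\omega$ for $(i,S)$ is the limit for $\tau\to0$ of its pullback under $\kappa_\tau$, acting on the loops in $S\neq\emptyset$.

\begin{example}[$n=4$, $k=0$]\label{ex:box}
The basis
\begin{equation}\label{eq:basis}
e_1=z_i,\quad e_2=z_{i+1},\quad e_3=-z_i-z_{i+2},\quad e_4=-z_{i+3}
\end{equation}
is adapted to $i$. In its chart, the four-point amplituhedron on the loops $S$ is given by
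\begin{equation}\label{eq:box}
0<t_a<1,\quad v_a>0,\quad y_a^2>0,\quad(y_a-J)^2>0,\quad(y_a-y_b)^2>0.
\end{equation}
We denote its canonical form by $\omega_S^\square$. For one loop, the functions $t/(1-t)$, $v$, $y^2$, $(y-J)^2$ identify \eqref{eq:box} birationally with an orthant, and the form is $dy/(t(1-t)\,y^2\,(y-J)^2)$.
\end{example}

\begin{proposition}\label{prop:coll}
For all $n,k,Z,Y$ and every basis adapted to $i$, the collinear limit of $\omega_A$ for $(i,S)$ is $\omega_S^\square\wedge\omega_{A\setminus S}$.
\end{proposition}

\begin{proof}
First let $Y$ vary and use the basis \eqref{eq:basis}. Its determinant $\langle X_iX_{i+2}\rangle$ is positive on $\cA_{n,k,0}$. We compute the limit of the amplituhedron at a generic point. For $a\in S$, the bivector $\ell_a$ of $\kappa_\tau(y_a)$ tends to $(1-t_a)X_i+t_aX_{i+1}$. Its brackets with $X_{i-1}$ and $X_{i+2}$ tend to positive multiples of $t_a$ and $1-t_a$. They have the same sign exactly when $0<t_a<1$. In that case $\langle\ell_aX_j\rangle>0$ for all $j\ne i,i+1$ and small $\tau$. Moreover, if $b\notin S$ and $\ell_b$ satisfies condition 2 of Definition \ref{def:A}, then
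\[ \langle\ell_a\ell_b\rangle\longrightarrow(1-t_a)\langle X_i\ell_b\rangle+t_a\langle X_{i+1}\ell_b\rangle>0. \]
So the inequalities between $S$ and its complement are automatic. The other inequalities for $S$ are the last three in \eqref{eq:box}.

By Lemma \ref{lem:flips}, we may count sign flips in $(\langle\ell_az_iz_j\rangle)_{i<j<i+n}$. The first entry is positive, and the second is a positive multiple of $-v_a$. The others tend to $t_a\langle z_iz_{i+1}z_{i+2}z_j\rangle$. This last sequence starts with a positive entry and has $k$ flips. The total is thus $k+2$ exactly when $v_a>0$. Hence the limit set is the product of \eqref{eq:box} with the amplituhedron on $A\setminus S$. Lemma \ref{lem:limit} gives the claim for generic $Y$. The order in $\tau$ of each denominator is the same for all $Y\in\cA_{n,k,0}$, so the claim holds at the chosen $Y$.

Any other adapted basis is the image of \eqref{eq:basis} under a linear map $G$ preserving $X_i$ and $X_{i+1}$. In the basis $z_{i+1},z_i,z_{i+2},z_{i+3}$, the matrix $G$ is upper triangular with $G_{23}=0$, and $\kappa_\tau$ is induced by ${\rm diag}(\tau^{-1},1,1,\tau)$. Therefore $\kappa_\tau^{-1}G\kappa_\tau$ tends to the diagonal part $G_0$ of $G$. The change of basis thus replaces $\omega_S^\square$ by $G_0^*\omega_S^\square$. The four-point amplituhedron is invariant under positive diagonal matrices. By Zariski density, $\omega_S^\square$ is invariant under all diagonal matrices.
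\end{proof}

\begin{corollary}\label{cor:conn}
The integrand $\omega_A^c$ is tame. Its collinear limit for $(i,S)$ is zero if $S\ne A$, and it is the connected four-point form $\omega_A^{\square,c}$ if $S=A$. For generic $(Z,Y)$, the integrand $\omega_A^{\rm rat}$ is tame and all its collinear limits are zero.
\end{corollary}

\begin{proof}
The form $\omega_A^c$ is a combination of products of forms $\omega_{A'}$, so it is tame and its limits exist. By Proposition \ref{prop:coll}, the stated limits, together with $\omega^c_{A'}$ for $A'$ disjoint from $S$, solve the limit of the recursion \eqref{eq:conn}. That recursion has only one solution.

For $k=0$, Propositions \ref{prop:tame} and \ref{prop:coll} are identities that are rational in $z$ and hold for positive $z$. They therefore hold for generic $z$, and hence for $\omega^{\rm MHV}_A$ at generic $(Z,Y)$. Consequently $\omega^c_A-\omega^{{\rm MHV},c}_A$ is tame and has vanishing collinear limits. By \eqref{eq:conn}, the form $\omega_A^{\rm rat}$ is the sum over all partitions of $A$ of the products of these differences.
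\end{proof}

\section{The Symanzik polytope}\label{sec:4}

We regard $E$ as the edge set of a graph with vertices $1,\dots,L$ and \emph{roots} $x_1,\dots,x_n$. Identifying all roots gives a graphic matroid of rank $L$. Its bases are the \emph{rooted forests}: spanning forests with exactly one root in each component. A \emph{bridged forest} is a spanning set of this matroid with $L+1$ edges whose unique circuit is a path between non-adjacent roots $x_i,x_j$. The Symanzik polynomials are
\begin{equation}\label{eq:UF}
U=\sum_{T\text{ rooted}}\ \prod_{e\in T}\alpha_e,\qquad F=\sum_{T'\text{ bridged}}x_{ij}^2\prod_{e\in T'}\alpha_e.
\end{equation}
Their coefficients are positive. For $w\in\R^E$ put $w(T)=\sum_{e\in T}w_e$. The normal cone of the Newton polytope of $U+F$ at a rooted forest $T$ is
\[ \cC_T=\{w\in\R^E: w(T)\ge w(T')\text{ for all rooted or bridged forests }T'\}. \]

Let $E[S]$ be the set of edges with both ends in $S$, and $E(S)$ the set of edges with at least one end in $S$. Table \ref{tab:rays} lists four types of vectors $\xi\in\R^E$, where $S\subset[L]$ is nonempty. The number $d(\xi)$ is the maximum of $\xi$ on rooted forests. We call $\xi$ \emph{tight} for $T$ if $\xi(T)=d(\xi)$. The last column is used in Section \ref{sec:5}. We also put
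\[ h_i(w)=\max_aw_{ai},\qquad h(w)=\max_ih_i(w). \]

\begin{table}[h]
\centering
\begin{tabular}{c|l|c|l}
type & vector $\xi$ & $d(\xi)$ & substitution $\phi_\tau$ for $a\in S$\\ \hline
I & $-\one_{\{e\}}$ & $0$ & none\\
II & $-\one_{E(S)}$ & $-|S|$ & $y_a\mapsto y_a/\tau$\\
III & $\one_{E[S]}$, $|S|\ge2$ & $|S|-1$ & $y_a\mapsto y_b+\tau(y_a-y_b)$, $b\in S$ fixed\\
IV & $\one_{E[S\cup\{x_i,x_{i+1}\}]}$ & $|S|$ & $y_a\mapsto\kappa_\tau(y_a)$
\end{tabular}
\caption{Generators of the normal cones}\label{tab:rays}
\end{table}

\begin{theorem}\label{thm:cone}
Every $w\in\cC_T$ is a nonnegative combination of vectors from Table \ref{tab:rays} that are tight for $T$. It can be chosen so that the coefficients of type {\rm IV} sum to at most $L\max(0,h(w))$.
\end{theorem}

The proof takes three lemmas. Fix $w\in\cC_T$, and write $w=w^+-w^-$ with $w^+_e=\max(w_e,0)$. Let $T_i$ be the tree of $T$ with root $x_i$. Let $T[e]\subset T$ be the path joining the ends of $e$ after the roots are identified. Exchanging one edge of $T$, or adding one, shows that
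\begin{align}
w_e&\le w_t&&\text{for }t\in T[e],\label{eq:ex1}\\
w_e&\le0&&\text{if $e$ joins $T_i$ and $T_j$ with $i,j$ non-adjacent}.\label{eq:ex2}
\end{align}

Fix $i$. A \emph{chain} is a sequence $(e_0,t_1,e_1,\dots,t_r,e_r)$ with $r\ge0$, $e_s\notin T$ and $t_s\in T_i\cap T[e_{s-1}]\cap T[e_s]$, in which $e_0$ joins $T_i$ to $T_{i+1}$ and $e_1,\dots,e_{r-1}$ have both ends in $T_i$. Its \emph{weight} is $\sum_sw^+_{e_s}-\sum_sw^+_{t_s}$. By \eqref{eq:ex1}, the weight is at most $w^+_{e_s}$ for every $s$.

\begin{lemma}\label{lem:chain}
A chain whose last edge joins $T_i$ to $T_{i-1}$ has weight at most zero.
\end{lemma}

\begin{proof}
Take a shortest counterexample. All its edges have positive weight, so $w=w^+$ on it. If $t_{s'}\in T[e_s]$ with $s'>s+1$, delete the entries between $e_s$ and $t_{s'}$. If $t_{s'}\in T[e_s]$ with $s'<s$, delete those between $t_{s'}$ and $e_s$. By \eqref{eq:ex1}, neither operation lowers the weight. Hence $t_{s'}\in T[e_s]$ only for $s'\in\{s,s+1\}$. In particular, the entries of the chain are distinct.

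Put $T'=(T\setminus\{t_1,\dots,t_r\})\cup\{e_0,\dots,e_r\}$. The signed incidences of the $t_s$ with the fundamental circuits of the $e_s$ form a bidiagonal $r\times(r+1)$ matrix with entries $\pm1$. It has rank $r$, and its kernel is spanned by a vector with entries $\pm1$. So $T'$ is spanning, and its unique circuit is a signed sum of these $r+1$ fundamental circuits. Before the roots are identified, the first of them is a path from $x_i$ to $x_{i+1}$, the last is a path from $x_i$ to $x_{i-1}$, and the others are cycles. The circuit of $T'$ is therefore a path from $x_{i-1}$ to $x_{i+1}$. As $n\ge4$, the forest $T'$ is bridged. But $w(T')>w(T)$, a contradiction.
\end{proof}

The next step is a weight splitting of the kind used for matroid intersection \cite{Fra}.

\begin{lemma}\label{lem:split}
One can write $w_t^+=p_t+q_t$ with $p_t,q_t\ge0$ for $t\in T_i$, such that for all $e\notin T$ and all $t,t'\in T_i\cap T[e]$:
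\begin{enumerate}
\item $p_t\ge w_e^+$ if $e$ joins $T_i$ to $T_{i+1}$,
\item $q_t\ge w_e^+$ if $e$ joins $T_i$ to $T_{i-1}$,
\item $p_t+q_{t'}\ge w_e^+$ if both ends of $e$ lie in $T_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the chains with $t\in T[e_r]$ for which $r=0$ or both ends of $e_r$ lie in $T_i$. Let $p_t$ be the supremum of their weights and $0$. Then $p_t\le w_t^+$, so $q_t=w_t^+-p_t$ is nonnegative. Chains with $r=0$ give part 1. Part 2 follows from \eqref{eq:ex1} if $p_t=0$. Otherwise, append $(t,e)$ to the chains defining $p_t$ and apply Lemma \ref{lem:chain}. Part 3 follows from \eqref{eq:ex1} if $p_{t'}=0$. Otherwise, append $(t',e)$ to the chains defining $p_{t'}$. This gives $p_t\ge p_{t'}-w^+_{t'}+w_e^+$.
\end{proof}

\begin{lemma}\label{lem:neg}
The vector $-w^-$ is a nonnegative combination of tight vectors of types {\rm I, II, III}.
\end{lemma}

\begin{proof}
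It is a nonnegative combination of vectors $-\one_{E\setminus H}$ with $H=\{e:w_e\ge-\theta\}$. By \eqref{eq:ex1}, the set $T\cap H$ spans $H$ in the matroid. Let $S_1,\dots,S_r$ be the vertex sets of the components of $H$ without a root, including isolated vertices, and let $S$ be their union. Then
\[ -\one_{E\setminus H}=-\one_{E(S)}+\sum_j\one_{E[S_j]}-\one_{H'}, \]
where $H'$ consists of the edges outside $H$ that lie in the span of $H$. We have $T\cap H'=\emptyset$, $|T\cap E[S_j]|=|S_j|-1$ and $|T\cap E(S)|=|S|$. So all vectors that occur are tight.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
It remains to decompose $w^+$. Apply Lemma \ref{lem:split} to every tree. Define $w^{(i)}\in\R^E$ by $w^{(i)}_t=p_t$ on $T_i$ and $w_t^{(i)}=q_t$ on $T_{i+1}$. Put $w_e^{(i)}=\min_{t\in T[e]}w_t^{(i)}$ if both ends of $e$ lie in $T_i\cup T_{i+1}$, and $w_e^{(i)}=0$ otherwise. By Lemma \ref{lem:split} and \eqref{eq:ex2}, we have $w^+\le\sum_iw^{(i)}$, with equality on $T$. So $w^+-\sum_iw^{(i)}$ is a nonnegative combination of tight vectors of type I.

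For $\theta\ge0$, consider the edges $t$ of $T_i\cup T_{i+1}$ with $w_t^{(i)}>\theta$, and identify $x_i$ with $x_{i+1}$. The set $\{e:w_e^{(i)}>\theta\}$ consists of the edges with both ends in one component of this forest. Its indicator vector is thus a sum of tight vectors of types III and IV. Integrating over $\theta$ decomposes $w^{(i)}$. Each tight vector of type IV contains an edge $t\in T$ at a root, and the coefficients of those containing $t$ sum to $w_t^+$. This gives the last claim.
\end{proof}

\begin{remark}\label{rem:extra}
Suppose that we add a root $y_0$ which is non-adjacent to all $x_i$. Theorem \ref{thm:cone} then holds with the additional vectors $\xi=\one_{E[S\cup\{y_0\}]}$, for which $d(\xi)=|S|$. Indeed, \eqref{eq:ex2} applies to all edges leaving the new tree $T_0$. In the last proof we add a vector $w^{(0)}$, equal to $w^+$ on $T_0$ and extended by minima to the edges with both ends in $T_0$.
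\end{remark}

\section{Convergent integrals}\label{sec:5}

Let $\bar y$ be the critical point and $H$ the Hessian of $\sum_e\alpha_eD_e$. By the matrix-tree theorem, $\det H$ is a constant multiple of $U^4$, and the critical value is $F/U$. The Gaussian integral in \eqref{eq:I} is
\begin{equation}\label{eq:gauss}
\cG[N]=U^{-2}\,e^{-F/U}\,\big(\exp(\tfrac12\partial^\top H^{-1}\partial)\,N\big)(\bar y).
\end{equation}
The last two factors are invariant under affine changes of variables. In particular, $\cG[N]$ depends on the frame but not on the basis chosen for it. That basis can be taken adapted to any given $i$, because ${\rm SL}_2\times{\rm SL}_2$ acts transitively on matrices of rank one. We pass to logarithmic coordinates $\alpha_e=e^{w_e}$ and write $\cG[N]\,d\alpha=\rho_N(w)\,dw$. Then
\begin{equation}\label{eq:rho}
\rho_N=P\,U^{-r}\,e^{-F/U}
\end{equation}
for a polynomial $P$ in $\alpha$ and a positive integer $r$.

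For $\xi$ and $\phi_\tau$ as in Table \ref{tab:rays}, define $D_e^\tau$ and $N^\tau$ by
\[ D_e^\tau=\tau^{-2\xi_e}D_e\circ\phi_\tau,\qquad \phi_\tau^*\Big(\frac{N\,dy}{\prod_eD_e}\Big)=\frac{N^\tau\,dy}{\prod_eD_e^\tau}. \]
In each case $D_e^\tau$ is polynomial in $\tau$, and $\phi_\tau$ has Jacobian $\tau^{4d(\xi)}$.

\begin{lemma}\label{lem:scale}
If $N^\tau=O(\tau^s)$, then every exponent vector $\nu$ of $P$ satisfies $\nu\cdot\xi-r\,d(\xi)\le-s/2$. If $s\ge0$, then $\rho_N(w+p\,\xi)$ converges for $p\to\infty$, and the limit is obtained by replacing $N$ and $D_e$ with $N^0$ and $D_e^0$ in the Gaussian integral.
\end{lemma}

\begin{proof}
Put $e^p=\tau^{-2}$ and change variables by $\phi_\tau$ in \eqref{eq:gauss}. This expresses $\rho_N(w+p\,\xi)$ as $\prod_e\alpha_e$ times the Gaussian formula for the polynomial $N^\tau$ and the exponent $\sum_e\alpha_eD_e^\tau$. The role of $U$ is played by $\tau^{2d(\xi)}U(\tau^{-2\xi}\alpha)$, which has a positive limit. So the new Hessian is invertible at $\tau=0$, and its inverse, the critical point and the critical value are regular there. This proves the second claim. It also shows that $F/U$ stays bounded and that $\rho_N(w+p\,\xi)=O(\tau^s)$. By \eqref{eq:rho}, we get $P(\tau^{-2\xi}\alpha)=O(\tau^{s-2rd(\xi)})$ for all positive $\alpha$. This is the first claim.
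\end{proof}

Let $c_i$ be the vector of type IV with $S=[L]$, and put
\[ K=\bigcup_{i=1}^n\,(\R_{\ge0}\,c_{i-1}+\R_{\ge0}\,c_i). \]
We use the maximum norm on $\R^E$. The positive constants $C,\delta$ may change from line to line.

\begin{proposition}\label{prop:bound}
Let $\omega$ be a tame integrand on $[L]$ with numerator $N$. Let $f$ be an affine function of $y_1,\dots,y_L$, and put $\rho=\rho_{fN}$.
\begin{enumerate}
\item For each $\eps>0$ we have $|\rho|\,e^{-\eps\sigma}\le Ce^{-\delta|w|}$.
\item If all collinear limits of $\omega$ exist, and those with $S\ne[L]$ vanish, then $|\rho|\le Ce^{-\delta\dist(w,K)}$.
\item If all collinear limits of $\omega$ vanish, then $|\rho|\le Ce^{-\delta|w|}$.
\end{enumerate}
The bounds are uniform when $f$ and the frame vary in compact sets.
\end{proposition}

\begin{proof}
We first show that $(fN)^\tau=O(\tau)$ for types I, II and III. For type I we have $(fN)^\tau=\tau^2fN$. For type III this is the definition of tameness. For type II, pass to the chart in which $I$ is the origin and the old origin is at infinity. There $\phi_\tau$ multiplies the loops in $S$ by $\tau$. Since $I$ meets no $X_i$, the denominator has order $|S|(|S|-1)$ in $\tau$. The numerator has order at least $(|S|-1)(|S|-4)$, and the Jacobian is $\tau^{4|S|}$. So $\phi_\tau^*\omega=O(\tau^4)$, and $f$ costs at most one power of $\tau$. For type IV, the order of $(fN)^\tau$ is nonnegative if the collinear limit exists, and positive if it vanishes.

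Fix a rooted forest $T$, and consider the region where it maximizes $w$ among rooted forests. By \eqref{eq:rho}, we have $|\rho|\le Ce^{-F/U}\sum_\mu e^{\mu(w)}$. The sum runs over the linear forms $\mu(w)=\nu\cdot w-r\,w(T)$, where $\nu$ is an exponent of $P$. By Lemma \ref{lem:scale}, each $\mu$ is negative on the tight vectors of types I, II and III. In part 3 it is negative on all tight vectors. In part 2 the only exceptions are the tight $c_i$, on which $\mu\le0$. The vector $c_i$ is tight only if all loops lie in $T_i\cup T_{i+1}$, so the tight $c_i$ span a cone contained in $K$. For $w\in\cC_T$, Theorem \ref{thm:cone} now bounds $\mu(w)$ in the three cases by
\[ -\delta|w|+C\max(0,h(w)),\qquad-\delta\dist(w,K),\qquad-\delta|w|. \]

For the other $w$ in the region, the same bounds hold up to an error $C\dist(w,\cC_T)$. The distance to a polyhedral cone is at most a constant times the largest violation of its defining inequalities. Here the violated inequalities come from bridged forests, so $F/U\ge\delta\exp(\delta\dist(w,\cC_T))$. Thus $e^{-F/U}$ absorbs the error. In part 1, the factor $e^{-\eps\sigma}$ absorbs $e^{C\max(0,h)}$, since $\sigma\ge e^h$. In compact families, the degree and coefficients of $P$ are bounded, and the coefficients of $F$ are bounded away from zero. This gives uniformity.
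\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Part 1 follows from Corollary \ref{cor:conn} and Proposition \ref{prop:bound}(3). For part 2, we repeat the proof of Proposition \ref{prop:bound}(3) with the extra root of Remark \ref{rem:extra}. Fixing $y_0$ does not change the order in $\tau$ of any denominator, so the estimates for types I, II and III remain valid. The collinear limits vanish by Corollary \ref{cor:conn}, because $0\notin S$. For the new vectors we substitute $y_a\mapsto y_0+\tau(y_a-y_0)$ for $a\in S$. Tameness for $S\cup\{0\}$ gives the order $4|S|+5-4(|S|+1)=1$ or more. So every $\mu$ is negative on every tight vector.
\end{proof}

\begin{lemma}\label{lem:log}
For $\eps>0$, the integral $\cI_\eps$ converges absolutely on tame integrands, and it is multiplicative for products in disjoint sets of loops. Consequently
\[ \log M=\sum_{L\ge1}\frac{(-g^2)^L}{L!}\,\cI_\eps(\omega^c_{[L]}). \]
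\end{lemma}

\begin{proof}
Convergence is Proposition \ref{prop:bound}(1). The numerator of a product contains the factor $D_{ab}$ whenever $a$ and $b$ belong to different factors. We have $\cG[D_{ab}N']=-\partial\cG[N']/\partial\alpha_{ab}$ for every polynomial $N'$. For $\alpha_{ab}\to\infty$, the quantities $H^{-1}$ and $\bar y$ in \eqref{eq:gauss} stay bounded and $U\to\infty$, so $\cG[N']\to0$. Integrating over $\alpha_{ab}$ therefore removes the factor $D_{ab}$ and sets $\alpha_{ab}=0$. After this is done for all such pairs, the integral splits into a product. The formula for $\log M$ follows from \eqref{eq:conn} and the exponential formula.
\end{proof}

By the same lemma and dominated convergence, the integrals in Theorem \ref{thm:finite}(1) are the coefficients of $(-g^2)^L/L!$ in $\lim_{\eps\to0}M/M^{\rm MHV}$.

\section{The amplitude exponentiates}\label{sec:6}

Fix $L\ge1$. Let $N$ be the numerator of $\omega^c_{[L]}$, and put $W=\cI_\eps(\omega^c_{[L]})$. By Corollary \ref{cor:conn}, Proposition \ref{prop:bound}(2) applies to $N$. We write $\eps=e^{-\Lambda}$ and $\sigma_j=\sum_a\alpha_{aj}$. For an affine function $f$ on $\R^{2\times2}$, define
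\[ \Theta_j[f]=\sum_{a=1}^L\int_{\R^E}\eps\,\alpha_{aj}\,e^{-\eps\sigma}\,\rho_{f(y_a)N}\,dw. \]
Then $\partial W/\partial\Lambda=\sum_j\Theta_j[1]$. The same integrals describe the dependence on the frame.

Move the frame by a one-parameter subgroup of ${\rm SL}_4(\R)$. Equivalently, keep the chart, and move the points $x_i$ and the form by the inverse subgroup. It is generated by a vector field $V(y)=G_0+G_1y+yG_2+yG_3y$ with $2\times2$ matrices $G_i$. We have
\[ V(y)-V(y')=(G_1+y'G_3)(y-y')+(y-y')(G_2+G_3y). \]
So the derivative of $(y-y')^2$ along the flow is $(f(y)+f(y'))\,(y-y')^2$, for the affine function $f(y)=\frac12\tr(G_1+G_2)+\tr(G_3y)$. A dot denotes the derivative with respect to the parameter.

\begin{lemma}\label{lem:ward}
We have $\dot W=\sum_j\big(f(x_j)\,\Theta_j[1]+\Theta_j[f]\big)$.
\end{lemma}

\begin{proof}
Let $f_e$ be the sum of the values of $f$ at the two ends of $e$, and let $V$ act on all loops. Then $\dot D_e+V(D_e)=f_eD_e$. The form is transported by the flow, so $\dot N+{\rm div}(NV)=N\sum_ef_e$. The divergence of $Ne^{-\sum\alpha_eD_e}\,V$ integrates to zero over $\mathbb H^L$. Hence the derivative of $\cG[N]$ is $\sum_e\cG[f_e(1-\alpha_eD_e)N]$. In other words,
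\[ \dot\rho_N=\sum_e\frac{\partial}{\partial w_e}\,\rho_{f_eN}. \]
Integrate this over an interval of the parameter, and then against $e^{-\eps\sigma}$ times a smooth cutoff in $w$. Integrate by parts and remove the cutoff, using Proposition \ref{prop:bound}(1). The derivative of $-e^{-\eps\sigma}$ is $\eps\alpha_{aj}e^{-\eps\sigma}$ for $e=\{a,x_j\}$, and it is zero for the other edges.
\end{proof}

\begin{proposition}\label{prop:theta}
There are numbers $\gamma_L,\beta_L,\beta_L^+,\beta_L^-$, depending only on $L$, such that
\[ \Theta_j[f]=f(x_j)(\gamma_L\lambda_j+\beta_L)+\sum_\pm\beta_L^\pm\big(f(x_{j\pm1})-f(x_j)\big)+O(\eps^\delta). \]
The error is uniform when $f$ and the frame vary in compact sets.
\end{proposition}

We split $\Theta_j=\Theta_j^++\Theta_j^-$, where $\Theta_j^+$ is the integral over $\sigma_{j-1}\le\sigma_{j+1}$, and we treat $\Theta_j^+$ in three lemmas. Put $\rho_a=\rho_{f(y_a)N}$. The vectors $c_{j-1}$ and $c_j$ have weight at most $L$ on the monomials of $U$ and $F$. By Lemma \ref{lem:scale}, they have weight at most $rL$ on those of $P$. Both have weight $L$ on a rooted forest whose loops are all connected to $x_j$. Hence, for $p,q\ge0$,
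\begin{equation}\label{eq:tilde}
\rho_a(w+p\,c_j+q\,c_{j-1})=\tilde\rho_a(e^{-p},e^{-q},w),
\end{equation}
where $\tilde\rho_a$ is smooth on $[0,1]^2\times\R^E$. This function and its derivatives in the first two arguments are bounded by $Ce^{C|w|}$. The limit $\rho_a^+(w)=\tilde\rho_a(0,1,w)$ is invariant under translation by $\R c_j$. Taking the limit in Proposition \ref{prop:bound}(2) gives
\[ |\rho_a^+|\le Ce^{-\delta\dist(w,K^+)},\qquad K^+=\R c_j+(\R_{\ge0}\,c_{j-1}\cup\R_{\ge0}\,c_{j+1}). \]
We compare $\Theta_j^+[f]$ with
\begin{equation}\label{eq:Phi}
\Phi(\Lambda)=\sum_a\int_{\sigma_{j-1}\le\sigma_{j+1}}\eps\,\alpha_{aj}\,e^{-\eps(\sigma_j+\sigma_{j+1})}\,\rho_a^+\,dw.
\end{equation}
For $\Lambda\ge0$, let $\Sigma_\Lambda$ be the segment $\{p\,c_j+q\,c_{j-1}:p\ge q\ge0,\ p+q=\Lambda\}$.

\begin{lemma}\label{lem:local}
On the region $\sigma_{j-1}\le3\sigma_{j+1}$, the integrands of $\Theta_j[f]$ and of \eqref{eq:Phi} are bounded by $Ce^{-\delta\dist(w,\Sigma_\Lambda)}$. Moreover, $\Theta_j^+[f]=\Phi(\Lambda)+O(\eps^\delta)$.
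\end{lemma}

\begin{proof}
We have $\eps\alpha_{aj}e^{-\eps\sigma}\le(\sigma_j/\sigma)\,\eps\sigma e^{-\eps\sigma}\le Ce^{-(h-h_j)-|h-\Lambda|}$. On the given region, the first integrand is therefore bounded by $Ce^{-\delta\Psi}$, where
\[ \Psi(w,\Lambda)=\dist(w,K)+(h-h_j)+|h-\Lambda|+\max(0,h_{j-1}-h_{j+1}). \]
At $w=p\,c_i+q\,c_{i-1}$ we have $(h_{i-1},h_i,h_{i+1})=(q,p+q,p)$, and the other $h_{i'}$ are zero. It follows that $\Psi$ vanishes exactly for $w\in\Sigma_\Lambda$. The function $\Psi$ is nonnegative, piecewise linear and homogeneous in $(w,\Lambda)$. So it dominates a multiple of the distance to its zero set, and hence of $\dist(w,\Sigma_\Lambda)$.

For the second integrand, replace $K$ by $K^+$ and $h$ by $\max(h_j,h_{j+1})$. The zero set is the same. Indeed, at $w=p\,c_j+q\,c_{j+1}$ with $q\ge0$ we have $h-h_j=q$.

Fix a small $\eta>0$. The points at distance more than $\eta\Lambda$ from $\Sigma_\Lambda$ contribute $O(\eps^\delta)$ to both integrals. The other points fill a volume that is polynomial in $\Lambda$. They have the form $w_0+p\,c_j+q\,c_{j-1}$ with $|w_0|\le\eta\Lambda$ and $p\ge\Lambda/2\ge q\ge0$. There, $\rho_a-\rho_a^+$ is $O(e^{C\eta\Lambda-\Lambda/2})$ by \eqref{eq:tilde}, and so is $\eps(\sigma-\sigma_j-\sigma_{j+1})$. The claim follows for small $\eta$.
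\end{proof}

\begin{lemma}\label{lem:linear}
We have $\Phi(\Lambda)=\gamma\Lambda+\beta+O(e^{-\delta\Lambda})$ for some $\gamma,\beta$. If $f(x_j)=0$, then $\gamma=0$.
\end{lemma}

\begin{proof}
Translation by $\theta c_j$ shows that $\Phi(\Lambda+\theta)$ is the integral of the integrand in \eqref{eq:Phi} over $\sigma_{j-1}\le e^\theta\sigma_{j+1}$. For $0\le\theta\le1$, the difference $\Phi(\Lambda+\theta)-\Phi(\Lambda)$ is thus an integral over the slab $1<\sigma_{j-1}/\sigma_{j+1}\le e^\theta$. Translate by $\frac\Lambda2(c_{j-1}+c_j)$, which preserves the slab. The integrand becomes
\[ \sum_a\alpha_{aj}\,e^{-\sigma_j-\sqrt\eps\,\sigma_{j+1}}\,\tilde\rho_a(0,\sqrt\eps,w). \]
On the slab, $h_{j-1}-h_{j+1}$ is bounded. So the distance to the endpoint $\frac\Lambda2(c_{j-1}+c_j)$ of $\Sigma_\Lambda$ is at most $C\dist(\cdot,\Sigma_\Lambda)+C$. By Lemma \ref{lem:local}, the translated integrand is bounded by $Ce^{-\delta|w|}$, uniformly in $\eps$. It differs from its value at $\eps=0$ by at most $C\sqrt\eps\,e^{C|w|}$. These two bounds show that $\Phi(\Lambda+\theta)-\Phi(\Lambda)$ converges, with error $O(e^{-\delta\Lambda})$ uniformly in $\theta$. The limit is continuous and additive in $\theta$, so it equals $\gamma\theta$. Summing over unit steps proves the first claim.

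By Lemma \ref{lem:scale}, the function $\tilde\rho_a(0,\cdot,\cdot)$ is zero if $f$ vanishes on the line $x_jx_{j+1}$. Likewise $\tilde\rho_a(\cdot,0,\cdot)$ is zero if $f$ vanishes on the line $x_{j-1}x_j$. An affine function with $f(x_j)=0$ is a sum of two such functions. In that case $\tilde\rho_a(0,0,w)=0$, and hence $\gamma=0$.
\end{proof}

\begin{lemma}\label{lem:univ}
There are functions $\Phi_0,\Phi_1$, depending only on $L$, such that
\[ \Phi(\Lambda)=f(x_j)\,\Phi_0(\lambda_j)+\big(f(x_{j+1})-f(x_j)\big)\,\Phi_1(\lambda_j). \]
\end{lemma}

\begin{proof}
Use a basis adapted to $j$, and compute $\rho_a^+$ by Lemma \ref{lem:scale}. The polynomials $y_b^2$, $(y_b-J)^2$ and $(y_b-y_{b'})^2$ are unchanged in the limit. For $i\ne j,j+1$, the polynomial $D_{bi}$ becomes $d_i(t_b)$, where
\[ d_i(t)=(1-t)\,x_{ij}^2+t\,x_{i,j+1}^2. \]
The factor $f(y_a)$ becomes $f(x_j)+t_a(f(x_{j+1})-f(x_j))$. By Corollary \ref{cor:conn}, $N$ becomes
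\[ N^\square\,\prod_{b=1}^L\frac{\prod_{i\ne j,j+1}d_i(t_b)}{t_b(1-t_b)}, \]
where $N^\square$ is the numerator of $\omega^{\square,c}_{[L]}$. We have $d_{j-1}(t)=st$ and $d_{j+2}(t)=s'(1-t)$, with $s=x^2_{j-1,j+1}$ and $s'=x^2_{j,j+2}$. The remaining $d_i$ are positive on $[0,1]$.

The parameters $\alpha_{bi}$ with $i\ne j,j+1$ do not enter the Hessian. The critical equations for the coordinates $u_b$ say that each $\bar t_b$ is a weighted average of $0$, $1$ and the other $\bar t_{b'}$. So $\bar t_b$ lies in $[0,1]$ and is independent of these parameters. The critical value is $\sum_{b,i}\alpha_{bi}d_i(\bar t_b)$. Hence every Gaussian integral with this exponent decays exponentially in $\alpha_{bi}$ for $i\notin\{j-1,j,j+1,j+2\}$. As in Lemma \ref{lem:log}, integration over such an $\alpha_{bi}$ removes the factor $d_i(t_b)$ and sets $\alpha_{bi}=0$. These parameters occur nowhere else in \eqref{eq:Phi}, and Fubini's theorem applies by Lemma \ref{lem:local}.

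Finally, take $s\alpha_{b,j-1}$ and $s'\alpha_{b,j+2}$ as new variables. This removes $s$ and $s'$ from the integrand, and the domain becomes $\sigma_{j-1}\le s\,\sigma_{j+1}$. Translation by $(\log s)\,c_j$ restores the domain and replaces $\Lambda$ by $\Lambda+\log s=\lambda_j$. No other dependence on $n,k,Z,Y,I$ or $j$ remains.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:theta}]
By Lemma \ref{lem:linear}, up to $O(e^{-\delta\lambda})$ the function $\Phi_0(\lambda)$ is affine and $\Phi_1(\lambda)$ is a constant $\beta_L^+$. Lemmas \ref{lem:local} and \ref{lem:univ} then give the expansion of $\Theta_j^+[f]$. The argument for $\Theta_j^-[f]$ is the same, with the cyclic order reversed. It uses the limit along $c_{j-1}$ and a basis adapted to $j-1$, so that $t$ and $1-t$ exchange roles. Adding the two expansions proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
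Absolute convergence is part of Lemma \ref{lem:log}. When we sum Proposition \ref{prop:theta} over $j$, the terms with $\beta_L^\pm$ cancel. By Lemma \ref{lem:ward},
\[ \dot W=2\sum_jf(x_j)\,(\gamma_L\lambda_j+\beta_L)+O(\eps^\delta). \]
On the other hand, $\dot\lambda_{ij}=f(x_i)+f(x_j)$. For $n\ge5$, this gives $\dot\psi_i=f(x_i)$ in \eqref{eq:Q}. For all $n\ge4$ we obtain $\dot Q_n=\sum_jf(x_j)\lambda_j$. Therefore
\[ R_L(\eps,I)=W-2\gamma_LQ_n-\beta_L\sum_j\lambda_j \]
has derivative $O(\eps^\delta)$ along every one-parameter subgroup, locally uniformly in $I$.

The same computation with $f=1/2$ applies to $\partial/\partial\Lambda$, since $\partial\lambda_{ij}/\partial\Lambda=1$ and $\partial W/\partial\Lambda=\sum_j\Theta_j[1]$. Thus $\partial R_L/\partial\Lambda=O(e^{-\delta\Lambda})$. It follows that $R_L(\eps,I)$ has a limit for $\eps\to0$, with error $O(\eps^\delta)$. The limit is constant along one-parameter subgroups, as long as $I$ remains a frame. The group ${\rm SL}_4(\R)$ acts transitively on nonzero decomposable bivectors, so the limit is locally constant in $I$. By Lemma \ref{lem:log}, this proves \eqref{eq:main} with
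\[ \Gamma=-4\sum_{L\ge1}\frac{(-g^2)^L}{L!}\,\gamma_L,\qquad B=\sum_{L\ge1}\frac{(-g^2)^L}{L!}\,\beta_L. \]

For $n=4$ and $L=1$, Example \ref{ex:box} gives $N=x_{13}^2x_{24}^2$. Then $W$ is the massive box integral, which equals $2\lambda_1\lambda_2-\pi^2+o(1)$, see \cite{AHPS}. Hence $\gamma_1=1$ and $\Gamma=4g^2+\cdots$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BDS}]
By \cite[Lemma 2.3]{RST}, the set $\cA_{n,0,1}(Z)$ lies between the image of $\Gr(2,n)_{>0}$ and its closure. So it is connected, and $R$ takes the same value for all frames in it. For $n=4,5$, any two positive $n\times4$ matrices differ by an element of ${\rm SL}_4(\R)$ and a positive rescaling of the rows. For $n=5$, this holds because the unique linear relation among the rows has alternating signs. These operations, with ${\rm SL}_4(\R)$ also acting on $I$, change neither $M$ nor the $x_{ij}^2$. Hence $R$ is independent of $Z$. For $n=5$, expanding \eqref{eq:Q} gives $Q_5=\frac14\sum_i\lambda_i(\lambda_i+2\lambda_{i+1}-2\lambda_{i+2})$. Both formulas now follow from \eqref{eq:main}.
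\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AHPS} L.~F. Alday, J.~M. Henn, J.~Plefka and T.~Schuster. Scattering into the fifth dimension of $\mathcal N=4$ super Yang--Mills. arXiv:0908.0684.

\bibitem{ABDK} C.~Anastasiou, Z.~Bern, L.~Dixon and D.~A. Kosower. Planar amplitudes in maximally supersymmetric Yang--Mills theory. arXiv:hep-th/0309040.

\bibitem{AHT} N.~Arkani-Hamed, J.~Henn and J.~Trnka. Nonperturbative negative geometries: amplitudes at strong coupling and the amplituhedron. arXiv:2112.06956.

\bibitem{AHM} N.~Arkani-Hamed, A.~Hillman and S.~Mizera. Feynman polytopes and the tropical geometry of UV and IR divergences. arXiv:2202.12296.

\bibitem{ATT} N.~Arkani-Hamed, H.~Thomas and J.~Trnka. Unwinding the amplituhedron in binary. arXiv:1704.05069.

\bibitem{AT} N.~Arkani-Hamed and J.~Trnka. The amplituhedron. arXiv:1312.2007.

\bibitem{BDS} Z.~Bern, L.~J. Dixon and V.~A. Smirnov. Iteration of planar amplitudes in maximally supersymmetric Yang--Mills theory at three loops and beyond. arXiv:hep-th/0505205.

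\bibitem{BCT} J.~L. Bourjaily, S.~Caron-Huot and J.~Trnka. Dual-conformal regularization of infrared loop divergences and the chiral box expansion. arXiv:1303.4734.

\bibitem{BLP} J.~L. Bourjaily, C.~Langer and K.~Patatoukos. Locally-finite observables in sYM. arXiv:2102.02821.

\bibitem{BT} J.~L. Bourjaily and J.~Trnka. Local integrand representations of all two-loop amplitudes in planar SYM. arXiv:1505.05886.

\bibitem{BD} F.~Brown and C.~Dupont. Positive geometries and canonical forms via mixed Hodge theory. arXiv:2501.03202.

\bibitem{CO} S.~Caron-Huot and D.~O'Connell. Spinor helicity and dual conformal symmetry in ten dimensions. arXiv:1010.5487.

\bibitem{CH} D.~Corradini and J.~Henn. Unique loop integrands of planar $\mathcal N=4$ super Yang--Mills theory from soft and collinear factorization. arXiv:2611.37115.

\bibitem{CKN} L.~de la Cruz, D.~A. Kosower and P.~P. Novichkov. Finite integrals from Feynman polytopes. arXiv:2410.18014.

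\bibitem{Del} P.~Deligne. Th\'eorie de Hodge II. \emph{Publ. Math. IH\'ES} 40 (1971), 5--57.

\bibitem{DHS} G.~Dian, P.~Heslop and A.~Stewart. Internal boundaries of the loop amplituhedron. arXiv:2207.12464.

\bibitem{DHKS1} J.~M. Drummond, J.~Henn, G.~P. Korchemsky and E.~Sokatchev. Conformal Ward identities for Wilson loops and a test of the duality with gluon amplitudes. arXiv:0712.1223.

\bibitem{DHKS2} J.~M. Drummond, J.~Henn, G.~P. Korchemsky and E.~Sokatchev. Dual superconformal symmetry of scattering amplitudes in $\mathcal N=4$ super-Yang--Mills theory. arXiv:0807.1095.

\bibitem{Fra} A.~Frank. A weighted matroid intersection algorithm. \emph{J. Algorithms} 2 (1981), 328--336.

\bibitem{Gal} P.~Galashin. Amplituhedra and origami, I: tree level, and II: loop level. arXiv:2410.09574 and arXiv:2606.03439.

\bibitem{GHJMS} E.~Gardi, F.~Herzog, S.~Jones, Y.~Ma and J.~Schlenk. The on-shell expansion: from Landau equations to the Newton polytope. arXiv:2211.14845.

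\bibitem{GS} P.~Gille and T.~Szamuely. \emph{Central Simple Algebras and Galois Cohomology}. Cambridge University Press, 2006.

\bibitem{HNSS} J.~M. Henn, S.~G. Naculich, H.~J. Schnitzer and M.~Spradlin. More loops and legs in Higgs-regulated $\mathcal N=4$ SYM amplitudes. arXiv:1004.5381.

\bibitem{KPS} J.~Koefler, D.~Pavlov and R.~Sinn. The $m=2$ amplituhedron is a positive geometry. arXiv:2610.27903.

\bibitem{Ma} Y.~Ma. Identifying regions in wide-angle scattering via graph-theoretical approaches. arXiv:2312.14012.

\bibitem{RST} K.~Ranestad, R.~Sinn and S.~Telen. Adjoints and canonical forms of tree amplituhedra. arXiv:2402.06527.

\end{thebibliography}
\end{document}
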